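# The partition relation $\omega_1\to(\omega^\omega,n)^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\omega_1\to(\omega^\omega,n)^3$ for every finite $n$. The largest order type previously known, even for $n=4$, was $\omega+\omega+1$.

## 1. Introduction

The relation $\omega_1\to(\alpha,n)^3$ says that every $c:[\omega_1]^3\to2$ has a $0$-homogeneous set of order type $\alpha$ or a $1$-homogeneous set of size $n$. Whether it holds for all countable $\alpha$ and finite $n$ is a problem going back to Erdős and Rado [2], who proved $\mathbb R\to(\omega+m,4)^3$ for finite $m$. The best results known to me are the following.

- Milner and Prikry proved $\omega_1\to(\omega+m,4)^3$ [9] and $\omega_1\to(\omega+\omega+1,4)^3$ [10].
- Jones proved $\omega_1\to(\omega+m,n)^3$ [5] and $\omega_1\to(\omega+\omega+1,n)^3$ [7].
- For non-special partial orders, including $\mathbb R$, Jones obtained the targets $(\omega+\omega+1,4)$ and $(\omega+m,n)$ [6].

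The first open case was therefore $\omega_1\to(\omega+\omega+2,4)^3$. We settle it, together with every case up to the ordinal power $\omega^\omega$.

**Theorem.** $\omega_1\to(\omega^\omega,n)^3$ for every $n<\omega$.

**Corollary.** $\mathbb R\to(\omega^\omega,n)^3$ for every $n<\omega$, where $\mathbb R$ has its usual order.

*Proof of the Corollary.* Suppose $c:[\mathbb R]^3\to2$ has no $1$-homogeneous $n$-set. Fix an injection $f:\omega_1\to\mathbb R$. Give $t\in[\omega_1]^3$ colour $1$ if $c(f[t])=1$, or $c(-f[t])=1$, or $f$ is not monotone on $t$. Any sequence of five distinct reals contains a monotone triple. So by Ramsey's theorem the $1$-homogeneous sets have bounded finite size. On a $0$-homogeneous set of type $\omega^\omega$, one of $f,-f$ is increasing, and its image is as required. ∎

The problem remains open for $\alpha>\omega^\omega$.

**Method.** Our construction resembles the proof of a polarised relation by Klausner and Weinert [8, Lemma 6.12], who follow Jones. They build a homogeneous set from finite approximations, which can be extended because they stay compatible with a guiding ordinal that reflects into elementary submodels.

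We use finitely many guides at a time. Each is a generic filter of uncountable sets, attached to a reservoir of future points called a *node*. Nodes have three properties.

- Two consecutive descents inside a node have the same effect as one.
- On the sets in its submodel, a node descends according to a single global ultrafilter.
- When a node splits, its guide can be chosen again without disturbing the other nodes.

The use of forcing and absoluteness comes from Baumgartner and Hajnal [1]. Lemma 1 is a version of the Halpern–Lévy theorem [4]. The maximality argument in Section 4 imitates the use of minimal left ideals in compact semigroups.

For an ultrafilter $U$, we write $(Ui)\,\varphi(i)$ for $\{i:\varphi(i)\}\in U$. We write $g_*$ for the image of a filter under a map $g$.

## 2. Guides and supports

Fix $n\ge4$ and, in the ground model $V$, a colouring $c:[\omega_1]^3\to2$ with no $1$-homogeneous $n$-set. Throughout, $\omega_1$ means $\omega_1^V$.

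It suffices to find a $0$-homogeneous set of type $\omega^\omega$ in a forcing extension. Indeed, enumerate $\omega^\omega$ in type $\omega$. Consider the tree of order-preserving maps from finite initial parts of this enumeration into $\omega_1$ with $0$-homogeneous range. Its ill-foundedness is absolute.

Let $\mathbb P\in V$ be the poset of uncountable subsets of $\omega_1$, ordered by inclusion. Put
$$\theta_0=(2^{\aleph_1})^+,\qquad \theta_{j+1}=\beth_\omega(\theta_j)^+,\qquad \Theta=\beth_\omega(\textstyle\sup_j\theta_j)^+ .$$
A *sort* is a countable $S\prec H(\theta_0)$ in $V$ with $\mathbb P\in S$. Its *level* is $S\cap\omega_1$.

Let $\mathbb Q$ be the finite-support product of $\omega$ copies of $\mathbb P\cap S$ for each sort $S$. It is ccc. Let $G$ be $\mathbb Q$-generic, let $W=V[G]$, and let $q$ be $\mathbb P$-generic over $W$. Let $A_S$ be the set of generic filters added by the copies of $\mathbb P\cap S$, each tagged with $S$. These filters are the *guides*. The level of a guide is that of its sort.

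Sort-preserving permutations of the coordinates act on $\mathbb Q$. For a finite set $F$ of guides, an object is *$F$-supported* if it has a name $\tau$ such that $\Vdash\pi\tau=\tau$ whenever $\pi$ fixes the coordinates of $F$. It is *supported* if this holds for some $F$, and *invariant* if it holds for $F=\emptyset$. We use the same terms in $W[q]=V[q][G]$, with $V[q]$ as ground model. The supported subsets in $W[q]$ of an invariant set of $W$ are the values of the supported $\mathbb P$-names for such subsets.

Conditions $Z_l\in\mathbb P\cap S_l$, for $l<d$, determine a *box*: the set of tuples of distinct guides $b_l\in A_{S_l}$ with $Z_l\in b_l$. We use the following standard consequences of the symmetry lemma.

**(S1)** Anything defined from $F$-supported parameters is $F$-supported. The objects supported by a tuple $\bar a$ are the values $f(\bar a)$ of invariant functions $f$. A ground-model well-order of names therefore well-orders these objects, in any given rank, uniformly in $\bar a$. We use this to make choices canonically.

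**(S2)** (Continuity.) Suppose a statement with $F$-supported parameters holds of a tuple $\bar a$ of distinct guides outside $F$. Then it holds of all tuples outside $F$ in some box containing $\bar a$.

**(S3)** An $F$-supported subset of a ground-model set lies in the extension generated by $F$, and is a countable union of ground-model sets. In particular, a tuple of distinct guides outside $F$ meets every $F$-supported dense set of boxes.

**Lemma 1.** Work in $W$ or $W[q]$. Let $\mathcal B$ be an $F$-supported algebra of supported sets. Every $F$-supported proper filter on $\mathcal B$ extends to an $F$-supported ultrafilter on $\mathcal B$.

*Proof.* By canonical transfinite recursion, extend the filter to a maximal $F$-supported proper filter $\mathcal F$. Suppose that $\mathcal F$ does not decide $Y(\bar a)$, where the function $Y$ is $F$-supported and $\bar a$ avoids $F$. By maximality $\bar a$ is nonempty. By (S2), $Y(\bar b)$ is an undecided member of $\mathcal B$ throughout a box, whose sides we may take disjoint from each other and from $F$.

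Extend $\mathcal F$ to an arbitrary ultrafilter $\mathcal F'$, and colour $\bar b$ according to whether $Y(\bar b)\in\mathcal F'$. Each side of the box is a copy of Cohen forcing. The dense-matrix form of the Halpern–Läuchli theorem [3] gives a sub-box $s$ and a colour with this property: given finitely many conditions below each side of $s$, some finite product set of that colour has sides meeting all these conditions. Complementing $Y$ if necessary, assume that the colour is "$Y(\bar b)\in\mathcal F'$".

Then $\mathcal F\cup\{Y(\bar b):\bar b\in s\}$ has the finite intersection property. For suppose finitely many of the $Y(\bar b)$ had $\mathcal F$-null intersection. By (S2) this would persist when each guide involved is moved within a suitable condition. We could then move them all into a monochromatic product, contradicting $\mathcal F\subseteq\mathcal F'$.

This family is $F$-supported, which contradicts maximality. ∎

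**Conventions.** The letter $M$ denotes a countable elementary submodel of $H(\Theta)$ in $V$ containing $\mathbb Q$ and the $\theta_j$. "Almost all $M$" means all $M$ in a club of $V$.

By ccc, $M[G]\prec H(\Theta)^W$ and $M[G]\cap V=M$. Also, given any function on $H(\Theta)^W$ in $W$, almost all $M[G]$ are closed under it. The supported members of $M[G]$ form an invariant set, and they have supports of level below $M\cap\omega_1$. Put $A_M=A_{M\cap H(\theta_0)}$. Every $p\in A_M$ is $\mathbb P$-generic over $M[G]$.

From now on, $\Vdash$ refers to forcing with $\mathbb P$ over $W$. For a guide $p$, write $p\Vdash\psi$ if some $Z\in p$ forces $\psi$.

For a supported relation $\varphi(z)$ on $\omega_1$ in $W$, let $\varphi(q)$ mean that $\varphi$ holds on some member of $q$. By (S3) and genericity, exactly one of $\varphi(q)$ and $(\neg\varphi)(q)$ holds.

## 3. Admissible ultrafilters

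A *space* is an invariant set $I\in H(\Theta)^W$ of supported objects. An ultrafilter on $I$ means an ultrafilter on the algebra of its supported subsets.

An ultrafilter $U\in W$ on $I$ is *admissible* if it is supported, contains a countable set, and has a supported $\mathbb P$-name $\dot U$ for an ultrafilter on $I$ in $W[q]$ satisfying the following.

**(A1)** If $\varphi(i,z)$ is a supported relation, $Z\in\mathbb P$, and $(Ui)\,\varphi(i,z)$ for all $z\in Z$, then $Z\Vdash(\dot Ui)\,\varphi(i,q)$.

**(A2)** For almost all $M$, all $p\in A_M$ and all supported names $\dot Y\in M[G]$,
$$p\Vdash\dot Y\in\dot U\quad\Longrightarrow\quad\{i:p\Vdash i\in\dot Y\}\in U .$$

By (A1), $\dot U$ extends $U$. By taking complements, (A2) is an equivalence for almost all $M$. It follows that $\dot U$ is unique up to forced equality.

Admissibility is preserved by images under supported maps. It is also preserved by *sums*
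$$\lim_{i\to U}U_i=\{Y:(Ui)\,Y\in U_i\}$$
of supported families of admissible ultrafilters along an admissible $U$. In both cases the same formula, with dots, gives the required name. For sums, apply (A1) or (A2) twice, noting that only countably many $U_i$ matter.

By diagonal intersection, almost every $M$ satisfies (A2) for all admissible $U\in M[G]$.

**Lemma 2.** Every $F$-supported countable filter base of countable supported subsets of a space $I$ extends to an $F$-supported admissible ultrafilter.

*Proof.* Replacing $I$ by a suitable $I\cap M[G]$, assume that $I$ is countable. Say that an object is *below $\delta$* if it has a support whose levels are all less than $\delta$. Choose $\delta_0<\omega_1$ such that $F$, the members of $I$ and the members of the base are below $\delta_0$.

For $\delta_0\le\delta<\omega_1$ we construct increasing $F$-supported ultrafilters $U_\delta$, and names $\dot U_\delta$, measuring the sets below $\delta$. They will satisfy (A1) for relations below $\delta$.

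Lemma 1 gives $U_{\delta_0}$. Since $I$ is countable, (S3) shows that the sets required by (A1) are forced to have the finite intersection property. So Lemma 1 also gives $\dot U_{\delta_0}$. At limits take unions. At successors we apply Lemma 1 twice, and need only check the finite intersection property each time.

*Construction of $U_{\delta+1}$.* Add to $U_\delta$ all sets $\{i:p\Vdash i\in\dot Y\}$ such that
$$M\cap\omega_1=\delta,\quad p\in A_M,\quad I,\dot Y\in M[G],\quad \dot Y\text{ is supported},\quad p\Vdash\dot Y\in\dot U_\delta .$$
Consider $X\in U_\delta$ and finitely many of these sets, involving distinct guides $p_l$ of sorts $S_l$. Let $\dot Y_l$ name the intersection of the names used with $p_l$. Let $Z_l\in p_l$ force $\dot Y_l\in\dot U_\delta$.

Given conditions $Z_l'\subseteq Z_l$ in $S_l$, each set
$$\{i:\text{some }Z\subseteq Z'_l\text{ forces }i\in\dot Y_l\}$$
belongs to $U_\delta$. Choose $i\in X$ in all of them.

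The witness $Z$ for $\dot Y_l$ can be chosen in $S_l$. Indeed, for each constituent name $\dot Y\in M[G]$, the set of conditions forcing $i\in\dot Y$ is a countable union of subsets of $\mathbb P$ lying in $M$. These subsets lie in $S_l$, so elementarity of $S_l$ applies.

Thus the tuples of conditions forcing a common $i\in X$ into all the $\dot Y_l$ are dense below $(Z_l)_l$. By (S3), the tuple $(p_l)_l$ meets this set.

*Construction of $\dot U_{\delta+1}$.* Add to $\dot U_\delta$ the sets required by (A1). Suppose that $Z\Vdash\dot X\in\dot U_\delta$ and that $(U_{\delta+1}i)\,\varphi(i,z)$ for all $z\in Z$. We need $i$ and a condition $Z''\subseteq Z$ forcing $i\in\dot X$ such that $\varphi(i,z)$ holds on $Z''$.

Write $\varphi=\varphi_{\bar a}$, where $\bar a$ is the part of its support at level $\delta$. By (S2), the hypothesis holds of $\varphi_{\bar b}$ throughout a box $s$ containing $\bar a$. For a sub-box $s'$, let $\varphi'(i,z)$ say that $\varphi_{\bar b}(i,z)$ for some $\bar b\in s'$. This relation is below $\delta$, and $(U_\delta i)\,\varphi'(i,z)$ for all $z\in Z$. So (A1) gives $i$ and a condition $Z'\subseteq Z$ forcing $i\in\dot X$ such that $\varphi'(i,z)$ holds on $Z'$.

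By (S2), each $z\in Z'$ has a sub-box $s''$ of $s'$ throughout which $\varphi_{\bar b}(i,z)$ holds. There are countably many boxes of these sorts. By (S3), a single $s''$ works for all $z$ in some condition $Z''\subseteq Z'$. The boxes $s''$ admitting such $i$ and $Z''$ are thus dense below $s$, so $\bar a$ lies in one of them.

The unions of the $U_\delta$ and of the $\dot U_\delta$ satisfy (A1) and (A2). ∎

Fix an invariant, admissible, nonprincipal ultrafilter $\mathcal U$ on $\omega$.

## 4. Nodes

### Following a filter

A *$q$-filter* on a space $I$ is an invariant $\mathbb P$-name for a proper filter on the algebra of supported subsets of $I$ **lying in $W$**. Inclusions between $q$-filters are understood to be forced by every condition. By Lemma 1, every $q$-filter extends to a $q$-ultrafilter.

Let $\mathcal F\in M[G]$ be a $q$-filter on $I$, and let $p\in A_M$. An ultrafilter $U$ *follows $\mathcal F$ at $(M,p)$* if it is admissible and $\{p\}$-supported, contains $I\cap M[G]$, and contains every $X\in M[G]$ such that $p\Vdash X\in\mathcal F$. Such a $U$ exists by Lemma 2.

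Let $I^{(k)}$ be the space of triples $v=(N_v,p_v,U_v)$ in which $N_v\in V$ is a countable subset of $H(\theta_k)$, $p_v$ is a guide, and $U_v$ is a $\{p_v\}$-supported admissible ultrafilter on $I$. The label $N_v$ is needed only in Lemma 6. On any space of triples, put
$$T_Z=\{v:\text{some member of }p_v\text{ is contained in }Z\},\qquad \overline U=\lim_{v\to U}U_v .$$
A $q$-filter on such a space is *plain* if it is generated by the $T_Z$, for $Z\in q$, together with a family in $W$ of invariant sets.

Given $\mathcal F$ on $I$, let $\mathcal F^*$ be the plain $q$-filter on $I^{(k)}$ whose invariant generators are
$$\operatorname{Fol}(\mathcal F,\mathcal C)=\{(M\cap H(\theta_k),p,U):M\in\mathcal C,\ U\text{ follows }\mathcal F\text{ at }(M,p)\},$$
for clubs $\mathcal C\in V$. Directly from the definition,
$$Z\Vdash X\in\mathcal F\quad\Longrightarrow\quad Z\Vdash\{v:X\in U_v\}\in\mathcal F^*. \tag{1}$$
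So for almost all $M$, if $U$ follows $\mathcal F^*$ at $(M,p)$, then $\overline U$ follows $\mathcal F$ there.

**Lemma 3 (lifting).** Let $g$ be an invariant, guide-preserving map between spaces of triples. Let $\mathcal H$ be plain, with $g_*\mathcal H\subseteq\mathcal F$. For almost all $M$, every $U'$ following $\mathcal F$ at $(M,p)$ equals $g_*U$ for some $U$ following $\mathcal H$ there.

*Proof.* Using an enumeration of $M$ in $V$, list the invariant sets in $M[G]$ that every condition forces into $\mathcal H$. Let $H_m$ be the intersection of the first $m$. By (S1) there is a canonical invariant section $\kappa_m:g[H_m]\to H_m$ of $g$, and we may assume it lies in $M[G]$.

Since $g[H_m]\in U'$, we can put $U=\lim_{m\to\mathcal U}(\kappa_m)_*U'$. Then $g_*U=U'$, and $U$ concentrates on $M[G]$. It contains every $H_m$, and every $T_Z$ with $Z\in p$. As $\mathcal H$ is plain, $U$ follows it. ∎

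### Balanced nodes

Define spaces $\Omega_j$ of *nodes of order $j$* recursively. Let $\Omega_0=\omega_1$. Its members are called *points*. Let
$$\Omega_{j+1}=\{v\in\Omega_j^{(j+1)}:U_v\text{ is balanced}\}.$$
For $j\ge1$, the *restriction* $r:\Omega_{j+1}\to\Omega_j$ is
$$r(N,p,U)=(N\cap H(\theta_j),p,\overline U).$$
Every admissible ultrafilter on $\Omega_0$ or $\Omega_1$ counts as *balanced*. For $j\ge2$, an admissible $U$ on $\Omega_j$ is balanced if $r_*U=\overline U$. Sums of balanced ultrafilters are balanced, so $r$ is well defined.

For a $q$-filter $\mathcal F$ on $\Omega_j$, with $j\ge1$, let $\operatorname{Lim}\mathcal F$ be the image of $\mathcal F^*$ under the map
$$\Omega_j^{(j)}\to\Omega_j,\qquad (N,p,U)\mapsto(N,p,\overline U).$$
The operation $\operatorname{Lim}$ is monotone and its values are plain. Call $\mathcal F$ *closed* if $\mathcal F\subseteq\operatorname{Lim}\mathcal F$.

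**Lemma 4.** Let $\mathcal F$ be a $q$-filter on $\Omega_i$, and let $1\le j\le i+1$. Let $I$ be either $\Omega_i^{(j)}$ or its subspace where $U_v$ is balanced, taking the latter if $j=i+1$. Suppose the trace $\mathcal H$ of $\mathcal F^*$ on $I$ is proper. Let $g:I\to\Omega_j$ apply the bar operation $i+1-j$ times to the third coordinate. Then $g_*\mathcal H$ is closed.

*Proof.* Fix a club $\mathcal C$. For almost all $M\in\mathcal C$, any $U'$ following $g_*\mathcal H$ at $(M,p)$ lifts to some $U$ following $\mathcal H$. Then $\overline U$ follows $\mathcal F$, and it is balanced when this is required. Moreover,
$$(M\cap H(\theta_j),p,\overline{U'})=g\big(M\cap H(\theta_j),p,\overline U\big).$$
So the generator $g[I\cap\operatorname{Fol}(\mathcal F,\mathcal C)]$ belongs to $\operatorname{Lim}(g_*\mathcal H)$. ∎

In particular, $\operatorname{Lim}\mathcal F$ is always closed. Increasing unions preserve closedness, so canonical recursion extends any closed $q$-filter to a maximal one, $\mathcal G$. Then $\mathcal G=\operatorname{Lim}\mathcal G$, and hence $\mathcal G$ is plain.

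**Proposition 5.** There are $q$-ultrafilters $\mathcal V_j$ on $\Omega_j$ such that $\mathcal V_0$ is generated by $q$ and $\mathcal V_{j+1}$ contains the trace of $\mathcal V_j^*$ on $\Omega_{j+1}$.

*Proof.* We also arrange the following.

- (a) For $j\ge1$, there is a maximal closed $\mathcal G_j$ with $\mathcal V_{j-1}^*{\restriction}\Omega_j\subseteq\mathcal G_j\subseteq\mathcal V_j$.
- (b) For almost all $M$ and all $p\in A_M$, some balanced ultrafilter follows $\mathcal V_j$ at $(M,p)$.

Lemma 4 gives $\mathcal G_1$, and $\mathcal V_1$ can be any $q$-ultrafilter extending it. For $j\le1$, (b) is automatic.

Suppose $j\ge1$ and $\mathcal V_j$ has been constructed. By (b) and Lemma 4, $\mathcal V_j^*{\restriction}\Omega_{j+1}$ is proper and closed. Extend it to a maximal closed $\mathcal G=\mathcal G_{j+1}$. The filter $r_*\mathcal G=r_*\operatorname{Lim}\mathcal G$ is closed by Lemma 4, and
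$$r_*\mathcal G\supseteq\operatorname{Lim}\mathcal V_j\supseteq\operatorname{Lim}\mathcal G_j=\mathcal G_j .$$
Maximality gives
$$r_*\mathcal G=\mathcal G_j. \tag{2}$$

*Ladders.* We define spaces $L_m$, maps $b:L_m\to\Omega_j$, and plain $q$-filters $\mathcal H_m$ on $L_m$ with $b_*\mathcal H_m=\mathcal G_j$. Start with $L_0=\Omega_j$, $b=\mathrm{id}$ and $\mathcal H_0=\mathcal G_j$. Put
$$L_{m+1}=\{(N,p,U)\in L_m^{(j+1)}:b_*U\text{ is balanced}\}.$$
On this space let $t(N,p,U)=(N,p,b_*U)\in\Omega_{j+1}$ and $b=r\circ t$. Let $\mathcal H_{m+1}$ be generated by the trace of $\mathcal H_m^*$ and the $t$-preimages of members of $\mathcal G$.

Apply Lemma 3 to $b_*\mathcal H_m\subseteq\mathcal V_j$. It shows that each set $t[L_{m+1}\cap\operatorname{Fol}(\mathcal H_m,\mathcal C)]$ contains $\Omega_{j+1}\cap\operatorname{Fol}(\mathcal V_j,\mathcal C')$ for some club $\mathcal C'$, and so belongs to $\mathcal G$. Hence $\mathcal H_{m+1}$ is proper and $t_*\mathcal H_{m+1}=\mathcal G$. By (2), $b_*\mathcal H_{m+1}=\mathcal G_j$.

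For $\lambda\in L_m$ and $i<m$, let $U_\lambda^i$ be the ultrafilter on $L_i$ obtained by barring $U_\lambda$ exactly $m-1-i$ times. Put
$$f_i(\lambda)=(N_\lambda,p_\lambda,b_*U_\lambda^i).$$
Thus $f_{m-1}=t$. For $i<m-1$, the ultrafilter of $f_i(\lambda)$ is $\overline{(f_i)_*U_\lambda}$. Induction on $m$ now gives
$$f_i:L_m\to\Omega_{j+1},\qquad r\circ f_i=b,\qquad (f_i)_*\mathcal H_m\supseteq\mathcal G. \tag{3}$$
For the last assertion with $i<m-1$, note that for almost all $M$, if $U_\lambda$ follows $\mathcal H_{m-1}$ at $(M,p)$, then $(f_i)_*U_\lambda$ follows $\mathcal G$ there. Hence $(f_i)_*\mathcal H_m\supseteq\operatorname{Lim}\mathcal G=\mathcal G$.

*Averaging.* Given a supported sequence of admissible ultrafilters $E_m$ on $L_m$, define $\Phi$ on $\Omega_{j+1}$ by
$$X\in\Phi\iff(\mathcal Ui)(\mathcal Uk)(\mathcal Um)(E_m\lambda)(U_\lambda^k\mu)\ f_i(\mu)\in X. \tag{4}$$
Only $i<k<m$ matter here. By (3) and the definition of $f_i$, both $Y\in r_*\Phi$ and $Y\in\overline\Phi$ are equivalent to
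$$(\mathcal Ul)(\mathcal Um)(E_m\lambda)(U^l_\lambda\nu)\ b(\nu)\in Y,$$
with $l=k$ in the first case and $l=i$ in the second. So $\Phi$ is balanced.

Choose $q$-ultrafilters $\mathcal E_m\supseteq\mathcal H_m$ canonically. Define $\mathcal V_{j+1}$ by (4), with $\dot{\mathcal U}$ and $\mathcal E_m$ in place of $\mathcal U$ and $E_m$. By (3) and repeated use of (1), it contains $\mathcal G$. This proves (a).

For (b), choose canonically $E_m$ following $\mathcal E_m$ at $(M,p)$. For almost all $M$, three applications of (A2) for $\mathcal U$ show that $\Phi$ follows $\mathcal V_{j+1}$ at $(M,p)$. ∎

### The ultrafilters $D_j$

For $v\in\Omega_K$ and $j<K$, let $U_v^j$ be the ultrafilter on $\Omega_j$ obtained by barring $U_v$ exactly $K-1-j$ times. Let $U_v^K$ be principal at $v$.

In $W[q]$, extend each $\mathcal V_K$ canonically to an invariant ultrafilter $\widehat{\mathcal V}_K$ measuring all supported subsets of $\Omega_K$. Define
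$$X\in D_j\iff(\dot{\mathcal U}K)(\widehat{\mathcal V}_Kv)\ X\in\dot U_v^j .$$
We also write $D_j$ for its invariant name. By (1), balance, and the uniqueness of dotted extensions,
$$D_j\supseteq\mathcal V_j,\qquad \lim_{v\to D_{j+1}}\dot U_v=D_j,\qquad r_*D_{j+1}=D_j\ \ (j\ge1). \tag{5}$$

## 5. Chains and moves

A node $v\in\Omega_K$, with $K\ge1$, is *over $M$* if $N_v=M\cap H(\theta_K)$ and $U_v$ follows $\mathcal V_{K-1}$ at $(M,p_v)$.

**Lemma 6 (splitting).** To the nodes $v$ of order $K\ge2$ that are over some model, one can invariantly assign admissible ultrafilters $J_v$ on $\Omega_{K-1}\times\Omega_K$ with the following properties.

- **(J1)** The first marginal of $J_v$ is $U_v$.
- **(J2)** If $v\in X$ and $X$ has a support omitting $p_v$, then $(J_v(y,v'))\ v'\in X$.
- **(J3)** Suppose $v$ is over $M$, the name $\dot R\in M[G]$ is supported, and $p_v\Vdash\dot R\in D_{K-1}$. Then $(J_v(y,v'))\ p_{v'}\Vdash y\in\dot R$.

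*Proof.* Let $p=p_v$ have sort $S$, and let $v$ be over $M$. Write $v=f(p)$ with $f$ invariant and canonically chosen.

Represent $\mathbb P$-names for subsets of $\Omega_{K-1}$ as subsets of $\Omega_{K-1}\times\mathbb P$. Those in $M[G]$ are exactly those with a $\mathbb Q$-name in $N_v$, so this collection depends only on $v$. Consider the pairs $(\dot R,Z)$ where $\dot R$ is such a name, $\dot R$ is supported, $Z\in p$, and $Z\Vdash\dot R\in D_{K-1}$. Say that $(\dot R_1,Z_1)$ refines $(\dot R,Z)$ if $Z_1\subseteq Z$ and $Z_1\Vdash\dot R_1\subseteq\dot R$. The pairs form a countable, directed, $\{p\}$-supported set. By Lemma 2, choose a $\{p\}$-supported admissible $E$ containing all its cones.

For such a pair, let $Y$ be the set of $y$ forced into $\dot R$ by some $Z'\subseteq Z$. Then $Y\in M[G]$, and $Z\Vdash Y\in\mathcal V_{K-1}$ by (5). So $Y\cap M[G]\in U_v$. For $y\in Y\cap M[G]$, let $Z'(\dot R,Z,y)$ be the least witness in $S$.

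For each $Z'\in\mathbb P\cap S$, choose an invariant admissible $Q_{Z'}$ containing $\{p'\in A_S:Z'\in p'\}$. It is nonprincipal, since no guide is invariant. Put
$$X\in J_v\iff(E(\dot R,Z))\,(U_vy)\,(Q_{Z'(\dot R,Z,y)}\,p')\ (y,f(p'))\in X .$$
Almost every $p'$ here contains any prescribed member of $p$ and avoids any prescribed finite set. By (S2), $f(p')$ is almost always a node with guide $p'$, and (J2) holds. Properties (J1) and (J3) are built in. ∎

Fix a club $\mathcal C_1$ of models $M$ such that $M[G]$ contains $c$, the sequences $(\Omega_j)$, $(\mathcal V_j)$, $(D_j)$, and the maps $v\mapsto\dot U_v,J_v,\dot J_v$. Require also that (A2) hold at $M$ for every admissible $U\in M[G]$.

Recursively, say that $v\in\Omega_j$ *sees* a supported object $a$ if $v$ is over some $M\in\mathcal C_j$ with $a\in M[G]$. The set $\{v\in\Omega_j:v\text{ sees }a\}$ is forced into $\mathcal V_j$. Choose a club $\mathcal C_{j+1}\subseteq\mathcal C_j$ whose models $M[G]$ are closed under the map sending $a$ to this set. Thus if $v$ has order at least $2$ and sees $a$, then $U_v$-almost every node sees $a$.

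The *level* of a node of positive order is that of its guide, and the level of a point is the point itself. A *chain* is a finite sequence of nodes of strictly increasing levels, in which each node of positive order sees the sequence of its predecessors. We append a last symbol $\infty$ to every chain.

Let $d$ be a member of a chain. Consider forcing statements $\psi$ about predecessors of $d$ and the objects fixed above. Write $\psi[d]$, read "$d$ holds $\psi$", to mean:

- $p_d\Vdash\psi$, if $d$ has positive order;
- $\psi$ is true in $W[q]$, if $d=\infty$;
- $\varphi(d)$, if $d$ is a point and $\psi$ is $\varphi(q)$ for a specified relation $\varphi$ in $W$.

Points hold only statements of this last kind. For a relation $\varphi(\bar a;z)$ we abbreviate $\varphi(\bar a;q)[d]$ to $\varphi(\bar a)[d]$. By (A1), an admissible ultrafilter quantifier may be applied either before or after substituting $q$ for $z$. We therefore omit the dots from now on.

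There are three operations on chains.

- A *step* replaces a node $v$ of positive order by $y$, chosen according to $U_v$.
- A *split* replaces a node $v$ of order at least $2$ by $y,v'$, chosen according to $J_v$.
- An *insertion* puts $y$ just before $\infty$, chosen according to some $D_j$. Here we set $v=v'=\infty$.

**Lemma 7.** Almost every outcome of an operation is a chain. Each instance of the following also holds for almost every outcome. Parameters not displayed are members of the chain other than $v$.

- **(M1)** If $\psi[v]$, then $\psi[y]$ and $\psi[v']$, where these are defined.
- **(M2)** If $d$ lies after $v$ and holds "$\psi(o)$ for almost all outcomes $o$", then $\psi(o)[d]$.
- **(M3)** In a split, if $d$ lies after $v$ and $\psi(v)[d]$, then $\psi(v')[d]$.
- **(M4)** In a split or insertion producing $y$ of order $j$, if $v$ holds $(D_jy)\,\psi(y)$, then $\psi(y)[v']$.

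*Proof.* For insertions everything follows from $D_j\supseteq\mathcal V_j$. Otherwise, let $M$ witness that $v$ sees its predecessors.

Almost every $y$ lies in $M[G]$, and either sees those predecessors or is a point above their levels. By (J2), almost every $v'$ is over $M$. The witnessing model of a later node contains $v$, so it contains every member of some countable large set of outcomes. Hence almost every outcome is a chain.

For (M1), take $Z\in p_v$ forcing $\psi$. Almost every $y$ of positive order, and almost every $v'$, lies in $T_Z$. If $y$ is a point and $\psi$ is $\varphi(q)$, genericity of $p_v$ lets us take $Z$ on which $\varphi$ holds, and then $Z\in U_v$.

(M2) is (A2) when $d$ has positive order, and is immediate otherwise.

For (M3), fix a condition witnessing $\psi(v)[d]$ if $d$ is not a point, and apply (J2). The other parameters have supports omitting $p_v$, since levels in a chain are distinct.

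(M4) is (J3). ∎

We work in $W[q]$ from now on. At each operation we can satisfy any finitely many instances of Lemma 7.

## 6. Using the absence of $1$-homogeneous sets

Let $u,v$ be nodes of orders $i,j$. A word $w$ in the letters $1,2$ is *complete* for them if it has $i$ ones and $j$ twos. For complete words define
$$\begin{aligned}
F_\emptyset(x,y;z)&\iff x<y<z\text{ and }c\{x,y,z\}=1,\\
F_{1w}(u,v;z)&\iff(U_uu')\,F_w(u',v;z),\\
F_{2w}(u,v;z)&\iff(U_vv')\,F_w(u,v';z).
\end{aligned}$$

**Lemma 8.** If $w'$ results from $w$ by replacing an occurrence of $11$ with $1$, then $F_w(u,v;z)\iff F_{w'}(r(u),v;z)$. The same holds for $22$ and $v$.

*Proof.* Induct on the position of the occurrence. If it is at the beginning, use $U_{r(u)}=\overline{U_u}$. If $w$ begins with $2$, apply the induction hypothesis under the first quantifier. If $w$ begins with $1$ and the occurrence is later, then $u$ has order at least $3$. Apply the induction hypothesis and $r_*U_u=\overline{U_u}=U_{r(u)}$. The case of $22$ is symmetric. ∎

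The *reduction* of a word collapses each run of equal letters to one letter. Let $w$ be a reduced word containing both letters, and let $u,v$ have orders at least $|w|$. Define $F_w(u,v;z)$ using any complete word with reduction $w$. Lemma 8 shows that this is well defined. If $w$ begins with $1$ and $u$ has order greater than $|w|$, then
$$F_w(u,v;z)\iff(U_uu')\,F_w(u',v;z). \tag{6}$$

**Lemma 9.** Let $u_1,\dots,u_{n-1},u_n=\infty$ be a chain. Suppose either that $w$ is empty and all the nodes are points, or that $w$ is reduced, contains both letters, and all the nodes have order at least $|w|$. Then $F_w(u_i,u_j)[u_k]$ cannot hold for all $i<j<k$.

*Proof.* Suppose it does, and first let $w$ be nonempty. Let $a$ be the word $1\,2\cdots(n-1)$, and let $a'$ be its reverse. According as $w$ is
$$(12)^m,\quad(12)^m1,\quad(21)^m,\quad(21)^m2,$$
let $s$ be
$$a^m,\quad a^ma',\quad(a')^m,\quad(a')^ma.$$
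The restriction of $s$ to any two letters $i<j$ reduces to $w$, after renaming them $1,2$. Each letter occurs at most $|w|$ times. Repeat letters in place until $i$ occurs as many times as the order of $u_i$.

Read $s$ from left to right, performing a step at the $i$th node whenever the letter is $i$. By (M1) and (M2), we can maintain that the $k$th member holds $F$ of the $i$th and $j$th members, for the restriction of the unread word to $i,j$.

We end with points $x_1<\dots<x_{n-1}$, which is also the situation when $w$ is empty. They form a $1$-homogeneous set, and $F_\emptyset(x_i,x_j;q)$ holds for all $i<j$. Any point in a suitable member of $q$ completes a $1$-homogeneous $n$-set, a contradiction. ∎

**Lemma 10.** For all $i,j$ and every word $w$ with $i$ ones and $j$ twos, every condition forces
$$(D_iu)(D_jv)\ \neg F_w(u,v;q).$$

*Proof.* Suppose this fails for some generic $q$. If $i=0$, then (5) reduces us to $i=j=0$. If $i>0=j$, then (5) lets us replace $j$ by $1$ and $w$ by $2w$. If both letters occur, Lemma 8 and (5) let us assume that $w$ is reduced and $i=j\ge|w|$.

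Insert nodes $u_1,\dots,u_{n-1}$ of order $j$ successively. Choose $u_k$ so that $(D_jv)\,F_w(u_k,v;q)$ holds, and $F_w(u_l,u_k;q)$ holds for all $l<k$. By (M1), we can also arrange $F_w(u_l,u_m)[u_k]$ for $l<m<k$. This contradicts Lemma 9. ∎

Let $w$ be reduced, begin with $1$, and contain both letters. For $K>|w|$ and $v$ of order at least $K$, put
$$A_{w,K}(v;z)\iff(U_v^Kv^*)\,(J_{v^*}(y,v'))\ F_w(y,v';z).$$
The inner statement counts as false where $J_{v^*}$ is undefined. Let $a(w,K)$ be the statement $(D_Kv)\,A_{w,K}(v;q)$. By (5), it is equivalent to $(D_jv)\,A_{w,K}(v;q)$ for every $j\ge K$.

**Lemma 11.** For each such $w$, the statement $a(w,K)$ is false for all sufficiently large $K$.

*Proof.* Otherwise choose $|w|<K_2<\dots<K_{n-1}$ for which it is true. For $k=n-1,\dots,2$ we construct chains
$$v_k,u_{k+1},\dots,u_n=\infty,$$
with $v_k$ of order $K_k$, such that:

1. $F_w(a,b)[d]$ for any three members $a,b,d$, in that order;
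2. $A_{w,K_j}(v_k)[u_l]$ whenever $2\le j\le k<l$;
3. $a(w,K_j)[v_k]$ for all $j$.

An insertion gives $v_{n-1}$. Given $v_k$, split it into $y,u_k$. We can arrange the following.

- $F_w(y,u_k)[u_l]$ for $l>k$, by condition 2 and (M2).
- $F_w(u_k,u_j)[u_l]$ for $k<j<l$, by (M3).
- $F_w(y,u_j)[u_l]$ for $k<j<l$, by (6) and (M2).
- $A_{w,K_j}(y)[u_l]$ for $j<k<l$, by (M2).
- $A_{w,K_j}(y)[u_k]$ for $j<k$, by condition 3 and (M4).
- $a(w,K_j)[y]$ for all $j$, by (M1).

If $k>2$, take steps from $y$ down to order $K_{k-1}$, preserving these statements by (M1), (M2) and (6). This gives $v_{k-1}$. If $k=2$, put $u_1=y$. The resulting chain contradicts Lemma 9. ∎

## 7. The homogeneous set

For each $k\ge1$, use Lemma 11 to choose $m_k>2k$ such that $a(w,K)$ is false whenever $|w|\le2k$ and $K\ge m_k$. Let
$$\ell_k=(m_k+2k,\ m_k+2k-2,\ \dots,\ m_k+2,\ 0).$$

Every node in our chains will carry a *list*. This is a final segment of a specified $\ell_k$, and its first entry is the order of the node. The *rank* of the node is the number of nonzero entries in its list.

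A *descent* is the sequence of steps taking a node to the next order on its list. The resulting node carries the rest of the list.

A *birth* at a node $v$ of positive rank consists of a split into $y,v'$, followed by steps from $y$ to a node $u$ whose order is the next entry on the list of $v$. There is at least one such step. The node $v'$ keeps the list of $v$, and $u$ carries the rest of it. By (J1), $u$ is distributed as the result of a descent from $v$. Applying Lemma 7 to the successive operations shows that (M1)–(M4) hold for births, with $u$ in place of $y$.

A birth at $\infty$ is the insertion of a node $u$ carrying a whole list $\ell_k$.

We use three properties.

**Safety.** $\operatorname{Safe}(u,v;z)$ says that $\neg F_w(u,v;z)$ for every complete word $w$ obtained by interleaving the descents of $u$ with those of $v$. It is preserved by almost every descent of either node.

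**The property $\Gamma$.** $\Gamma(u)$ says that
$$(U_u^iu')(D_jy)\ \neg F_w(u',y;q)$$
for every $i$ at most the order of $u$, every $j$, and every word $w$ with $i$ ones and $j$ twos. By Lemma 8 and (5), it suffices to consider $j\le i+1$. So this is a finite conjunction, and it is preserved by almost every descent of $u$. By Lemma 10 and (5), every condition forces $(D_ju)\,\Gamma(u)$ for all $j$.

**The property $\Delta$.** $\Delta(v;z)$ says that, for each number $e$ less than the rank of $v$, almost every sequence of $e$ descents followed by a birth $(u,v')$ gives $\operatorname{Safe}(u,v';z)$. It too is preserved by almost every descent.

Let $\sigma_k$ be the following statement: for each final segment of $\ell_k$, with first entry $j$, we have $\Delta(v;q)$ for $D_j$-almost all $v$ carrying that list.

Each $\sigma_k$ is true. To see this, consider a birth at order $K$. Take the steps from $y$ to $u$, followed by any word occurring in $\operatorname{Safe}(u,v';z)$. Together they form a complete word for $y,v'$ that begins with $1$, contains both letters, and has at most $2k$ runs. For its reduction $w$, the statement $a(w,K)$ is false. There are finitely many such words, so (5) gives $\sigma_k$.

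We now perform births, starting with the chain consisting of $\infty$ alone. Writing $<$ for position in the chain, we maintain:

- **(I1)** $\operatorname{Safe}(a,b)[d]$ whenever $a<b<d$.
- **(I2)** $\Gamma(a)[d]$ whenever $a<d$ and $d$ is not a point.
- **(I3)** $\Delta(a)[d]$ whenever $a<d$.
- **(I4)** $\sigma_k[d]$ whenever $d$ has positive rank and its list comes from $\ell_k$.

**Lemma 12.** Almost every birth preserves (I1)–(I4).

*Proof.* Let the birth replace $v$ by $u,v'$. There are finitely many new requirements, of four kinds.

*Statements held by $u$ or $v'$ about predecessors of $v$.* These, and (I4), follow from (M1).

*Statements about $v'$ but not $u$, held by a later member.* These follow from (M3).

*Statements about $u$, held by a member $d$ after $v'$.* The requirement $\operatorname{Safe}(u,v')[d]$ follows from $\Delta(v)[d]$ and (M2). The others follow from the corresponding statements about $v$ and (M2), since all three properties are preserved by almost every descent.

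*Statements about $u$, held by $v'$.* These are $\operatorname{Safe}(a,u)[v']$ for $a<v$, together with $\Gamma(u)[v']$ and $\Delta(u)[v']$. Let $j$ be the order of $u$. In each case $v$ holds that the statement is true for $D_j$-almost all $u$. This follows, respectively, from $\Gamma(a)[v]$, from Lemma 10, and from $\sigma_k[v]$. Now apply (M4). ∎

*Proof of the Theorem.* Regard $v'$ as the continuation of $v$. Schedule $\omega$ births so that:

- the $k$th birth at $\infty$ uses the list $\ell_k$, and there are infinitely many such births;
- every node of positive rank that appears gives birth infinitely often.

Use Lemma 12 at each stage, and let $X$ be the set of points that appear.

Any three points $x<y<z$ of $X$ occur together in some chain, in that order. By (I1), $c\{x,y,z\}=0$.

A node of rank $i+1$ has an $\omega$-sequence of children of rank $i$, each placed to the right of the earlier children and their descendants. Position in a chain agrees with the ordinal order on points. By induction, the points descending from a node of rank $i$ have order type $\omega^i$. Hence
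$$\operatorname{otp}(X)=\sum_{k\ge1}\omega^k=\omega^\omega .$$
Thus $W[q]$ contains a $0$-homogeneous set of type $\omega^\omega$. By the absoluteness noted in Section 2, so does $V$. ∎

## References

1. J. Baumgartner and A. Hajnal, *A proof (involving Martin's axiom) of a partition relation*, Fund. Math. 78 (1973).
2. P. Erdős and R. Rado, *A partition calculus in set theory*, Bull. Amer. Math. Soc. 62 (1956).
3. J. D. Halpern and H. Läuchli, *A partition theorem*, Trans. Amer. Math. Soc. 124 (1966).
4. J. D. Halpern and A. Lévy, *The Boolean prime ideal theorem does not imply the axiom of choice*, Proc. Sympos. Pure Math. XIII, Part I (1971).
5. A. L. Jones, *More on partitioning triples of countable ordinals*, Proc. Amer. Math. Soc. 135 (2007).
6. A. L. Jones, *Partitioning triples and partially ordered sets*, Proc. Amer. Math. Soc. 136 (2008).
7. A. L. Jones, *Even more on partitioning triples of countable ordinals*, Proc. Amer. Math. Soc. 146 (2018).
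8. L. D. Klausner and T. Weinert, *The polarised partition relation for order types*, arXiv:1810.13316.
9. E. C. Milner and K. Prikry, *A partition theorem for triples*, Proc. Amer. Math. Soc. 97 (1986).
10. E. C. Milner and K. Prikry, *A partition relation for triples using a model of Todorčević*, Discrete Math. 95 (1991).
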